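\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Adv}{Adv}
\DeclareMathOperator{\sign}{sign}

\title{Key-Alternating Ciphers Approach Full Security\\ Against Adaptive Quantum Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Key-alternating ciphers interleave public permutations with additions of secret keys, and are the standard model for block ciphers such as AES. With $t$ random permutations on $N=2^n$ points and independent keys, they resist about $N^{t/(t+1)}$ classical queries. Against adaptive quantum adversaries, the best known guarantee has been $N^{1/3}$ queries, however many rounds are used. We prove that for even $t$ an adversary needs $N^{t/(t+4)}/\mathrm{poly}(n)$ queries, even if it can query the cipher, the public permutations, and all of their inverses adaptively and in superposition. Together with the classical attack, this shows that the quantum security of the construction is $N^{1-\Theta(1/t)}$. In particular, six rounds are secure beyond the birthday bound $N^{1/2}$.

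Compressed permutation oracles are sound only up to $N^{1/2}$ queries, so our proof does not record queries. We instead map the ideal experiment to the real one by three layers of local unitaries. Each of them takes a coherent majority vote over the rounds in which a given change to the cipher could be made.
\end{abstract}

\section{Introduction}

Key-alternating ciphers (KACs), also called iterated Even--Mansour ciphers, encrypt an $n$-bit block by alternately adding a secret round key and applying a public permutation. Their generic security is studied by drawing the $t$ public permutations at random and counting the queries needed to tell the cipher from an unrelated random permutation. For classical adversaries and independent round keys the answer is known. Writing $N=2^n$, about $N^{t/(t+1)}$ queries are necessary and sufficient \citep{Bogdanov12,Chen14}. Security therefore approaches the size of the whole codebook as rounds are added, which is one of the main theoretical arguments for the design.

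Quantum adversaries are considered in two models: (i) the Q1 model, where only the public permutations can be queried in superposition, and (ii) the Q2 model, where the cipher can be as well. One round is broken by $O(n)$ queries in the Q2 model \citep{Kuwakado12}, and resists $N^{1/3}$ queries in the Q1 model \citep{Alagic22}. \citet{Alagic26} recently proved that two rounds resist $N^{1/3}$ queries in the Q2 model. \citet{Bai25} asked how quantum security depends on $t$. They obtained bounds that grow with $t$, but these stay below $N^{1/2}$ and require the adversary to prepare all of its queries in advance. To our knowledge, no number of rounds was known to resist more than $N^{1/3}$ adaptive queries in either model.

In this paper we show that quantum security also approaches the whole codebook. We prove that an adaptive Q2 adversary making $q$ forward and inverse queries has advantage at most
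\[
n^7\,q\left(\frac{Cnq}{N}\right)^{\lfloor t/2\rfloor/2},
\]
where $C$ is an absolute constant (Theorem~\ref{th:main}). Thus $O(1/\epsilon)$ rounds resist $N^{1-\epsilon}$ quantum queries, and $\Omega(1/\epsilon)$ rounds are necessary for this even classically. Our bound does not determine the exact exponent for a given $t$.

The idea of the proof is as follows. For a fixed key, the real and ideal experiments differ by a permutation $w$ that measures how far the oracles are from satisfying the encryption equation. One can multiply $w$ by a transposition by swapping two entries of any one of the $t+1$ oracles. These $t+1$ swaps are commuting involutions, so their majority is a well-defined unitary, and it has the same effect on $w$. A query to one oracle notices this unitary only if the other $t$ votes are tied. That requires the adversary's state to depend on the relevant entries of $t/2$ further oracles, and the secret keys make this unlikely. We remove all of $w$ with three layers of such unitaries.

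We review earlier work in Section~\ref{sec:related}, and define the problem and the query model in Sections~\ref{sec:problem} and~\ref{sec:query}. Section~\ref{sec:chains} describes the local structure on which our unitaries act. Section~\ref{sec:majority} constructs them and proves our two technical theorems. Section~\ref{sec:security} derives the security bound and compares it with previous ones, and Section~\ref{sec:conclusions} lists the questions that remain.

\section{Related work}\label{sec:related}

The one-round cipher is due to \citet{Even97}. \citet{Bogdanov12} began the study of several rounds and gave an attack with $O(N^{t/(t+1)})$ queries for fixed $t$; see also \citet{Gazi13}. \citet{Lampe12} proved classical security up to $N^{t/(t+2)}$ queries for even $t$, which was the first bound with exponent tending to one. \citet{Chen14} then matched the attack. Our result is a quantum counterpart of that of \citet{Lampe12}.

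The closest work is that of \citet{Alagic26}, who bound the Q2 advantage for two rounds by $O(\sqrt{q^3/N})$. They build an isometry from the ideal experiment to the real one, and show that it nearly commutes with each query. We use the same outline. Their isometry acts on the databases of the compressed permutation oracle of \citet{Carolan26}, which extends the recording technique of \citet{Zhandry19}. That oracle is sound up to order $N^{1/2}$ queries, and this is tight \citep{CarolanMajenz26}. Our map acts on the permutations themselves.

\citet{Bai25} prove non-adaptive lower bounds of $N^{t/(2t+1)}$ queries in the Q1 model and $N^{(t-1)/(2t)}$ in the Q2 model. They also give a quantum walk attack with exponent $t(t+1)/((t+1)^2+1)$. Two rounds can be attacked with $O(nN^{1/2})$ Q2 queries \citep{Cai22}. Some assumption on the rounds is necessary, since the cipher is broken with $O(n)$ Q2 queries for every $t$ when all keys and all permutations are equal \citep{Kaplan16}. For a different construction, the sum of secret random permutations, \citet{Bhaumik26} and \citet{Choi26} prove quantum security by Fourier analysis.

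Several of our tools are standard. We use the hybrid argument of \citet{Bennett97} and the degree bound of \citet{Beals01}, whose version for permutations appears in \citet{Rosmanis22}. Lemma~\ref{le:influence} is a crude form of the eigenvalue computation of \citet{Diaconis81}. Writing a cycle as a product of two reflections is classical, and is used for routing by \citet{Alon94}. Routing a transposition through a third point is a comparison argument in the style of \citet{Diaconis93}. Lemma~\ref{le:count} follows the moment method for upper tails of subgraph counts \citep{Janson04}. We prove the versions of these tools that we need.

\section{Problem setup}\label{sec:problem}

Let $X=\{0,1\}^n$ and $N=2^n$. Given permutations $P_1,\dots,P_t$ of $X$ and keys $k_0,\dots,k_t\in X$, the $t$-round KAC is
\[
E(x)=k_t\oplus P_t\bigl(k_{t-1}\oplus\cdots P_2(k_1\oplus P_1(k_0\oplus x))\cdots\bigr).
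\]
The permutations and keys are uniform and independent. In the \emph{real} experiment, the adversary has quantum oracle access to $P_1,\dots,P_t,E$ and their inverses. In the \emph{ideal} experiment, $E$ is replaced by an independent uniform permutation. We write $\Adv_t(q)$ for the supremum, over computationally unbounded adversaries making $q$ queries in total, of the difference between the two acceptance probabilities.

\begin{fact}\label{fa:rounds}
$\Adv_{t+1}(q)\le\Adv_t(2q)$.
\end{fact}
\begin{proof}
An adversary for $t$ rounds can sample $P_{t+1}$ and $k_{t+1}$ itself, and compose its last oracle with $x\mapsto P_{t+1}(x)\oplus k_{t+1}$. This turns each experiment into the corresponding one for $t+1$ rounds. Each query is simulated by two: one writes an answer into an ancilla, and the other erases it.
\end{proof}

It therefore suffices to treat even $t$. Until Section~\ref{sec:security} we assume
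\begin{equation}\label{eq:parameters}
t=2s\ge2,\qquad m=2s+1,\qquad \kappa=7mn,\qquad 2\kappa^2\le N.
\end{equation}

\subsection{Basic notation}

We write $[m]=\{1,\dots,m\}$. For $A\subseteq X$, the group $\Sym(A)$ consists of the permutations of $X$ that fix every point outside $A$. Permutations are composed from right to left, and $(a\,a)$ is the identity. We identify a transposition with its two-point support, and write $\tau\in h$ if $\tau$ is one of the disjoint transpositions that make up an involution $h$. The identity counts as an involution.

For operators, $[G,G']=GG'-G'G$, and $\preceq$ is the positive semidefinite order. All projectors are orthogonal. Expectations are over uniform distributions unless stated otherwise. The letter $C$ denotes an absolute constant that may change from one occurrence to the next.

\section{Query setup}\label{sec:query}

Let $P_m$ be the inverse of the adversary's last oracle. The oracles then form a tuple $P=(P_1,\dots,P_m)$ in $\Omega=\Sym(X)^m$. A query is the unitary
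\[
O_P\,|i,\pm,x,y\rangle=|i,\pm,x,\,y\oplus P_i^{\pm1}(x)\rangle
\]
on the adversary's space $\cH$, where we suppress the workspace. As usual, we take the adversary to consist of unitaries $U_0,\dots,U_q$ and a final projective measurement. Its state after $\ell$ queries is
\[
\psi_\ell(P)=U_\ell O_P\cdots U_1O_PU_0|0\rangle .
\]

We regard $\psi_\ell$ as an element of the Hilbert space of functions $f:\Omega\to\cH$, with norm $\|f\|^2=\E_P|f(P)|^2$. Here $|\cdot|$ is the norm of $\cH$. The function $\psi_\ell$ does not depend on the keys. We use three kinds of operators on this space.

\begin{itemize}
\item \emph{Queries}: $(Of)(P)=O_Pf(P)$.

\item \emph{Query locations}: $(\Lambda_{i,x}f)(P)$ is the projection of $f(P)$ onto the basis vectors that begin with $(i,+,x)$ or $(i,-,P_i(x))$. The projectors $\Lambda_{i,x}$, for $i\in[m]$ and $x\in X$, are mutually orthogonal, sum to $I$, and commute with $O$.

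\item \emph{Differences}: $(R_j^\rho f)(P)$ is the value of $f$ at the tuple obtained by replacing $P_j$ with $P_j\rho$. Thus $R_j^\rho R_j^\sigma=R_j^{\rho\sigma}$. For $S\subseteq[m]$ and $a,b\in X^S$, we put
\[
D_{a,b}=\prod_{j\in S}\bigl(I-R_j^{(a_j\,b_j)}\bigr).
\]
\end{itemize}

Throughout, $(i,S)$ ranges over the pairs with $i\in[m]$, $S\subseteq[m]\setminus\{i\}$ and $|S|=s$. For such a pair we define
\[
e^f_{i,S}(P,x,a,b)=\bigl|(\Lambda_{i,x}D_{a,b}f)(P)\bigr|^2 .
\]
This measures the part of the state that is about to query entry $x$ of $P_i$ and that also depends on specified entries of $s$ other oracles. For $f=\psi_\ell$ it is at most $4^s$.

\section{Chains and cells}\label{sec:chains}

Put $k_m=k_0$, and fix the key $k=(k_1,\dots,k_m)$. All objects in this section depend on $k$. For $P\in\Omega$ define
\[
L_0=\id,\qquad L_j(c)=P_j(L_{j-1}(c))\oplus k_j,\qquad W=L_m .
\]
We think of $c\in X$ as naming a \emph{chain}, which enters $P_j$ at the point $L_{j-1}(c)$. The map $P\mapsto(L_1,\dots,L_m)$ is a bijection of $\Omega$. Hence the \emph{fibers} $\Omega_w=\{P:W=w\}$ all have the same size. We write $\Pi_w$ for multiplication by the indicator of $\Omega_w$.

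Since $L_t(c)=E(c\oplus k_0)$, the equation $P_m=E^{-1}$ is equivalent to $W=\id$. So the real experiment draws $k$ uniformly and then draws $P$ uniformly from $\Omega_{\id}$. The ideal experiment draws $k$ and $w$ uniformly and then draws $P$ uniformly from $\Omega_w$.

\begin{definition}
For $j\in[m]$ and $\sigma\in\Sym(X)$, let $\theta_j^\sigma:\Omega\to\Omega$ replace $L_l$ by $L_l\sigma$ for every $l\ge j$. The \emph{switching operator} $T_j^\sigma$ is the unitary given by $(T_j^\sigma f)(P)=f(\theta_j^\sigma P)$.
\end{definition}

The map $\theta_j^\sigma$ changes only the oracle $P_j$, which becomes $P_jL_{j-1}\sigma L_{j-1}^{-1}$. It changes $W$ to $W\sigma$, whichever $j$ is used.

For a set $A\subseteq X$ of chains, let $A_j=L_{j-1}(A)$ and $A_S=\prod_{j\in S}A_j$. Let $\Lambda_i^A$ be the projector that acts at $P$ as $\sum_{x\in A_i}\Lambda_{i,x}$. It selects the queries to $P_i$ that lie on a chain of $A$, and it commutes with $O$ and with every $\Pi_w$.

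\begin{fact}\label{fa:commute}
The following hold for all $i,j\in[m]$.
\begin{enumerate}
\item[(a)] If $\sigma$ and $\rho$ commute, then so do $T_i^\sigma$ and $T_j^\rho$.
\item[(b)] If $\sigma(A)=A$, then $T_j^\sigma$ commutes with $\Lambda_i^A$.
\item[(c)] If $\sigma$ fixes $A$ pointwise, or if $\sigma(A)=A$ and $j\ne i$, then $T_j^\sigma$ commutes with $O\Lambda_i^A$.
\item[(d)] If $\tau$ is a transposition, then $T_j^\tau\Pi_w=\Pi_{w\tau}T_j^\tau$.
\end{enumerate}
\end{fact}
\begin{proof}
Parts (a) and (d) follow from the definition. The action of $\Lambda_i^A$ at $P$ is determined by the two sets $L_{i-1}(A)$ and $L_i(A)$. The action of $O\Lambda_i^A$ is determined by the set of pairs $\{(L_{i-1}(c),L_i(c)):c\in A\}$. Under the hypotheses of (b) and (c), respectively, $\theta_j^\sigma$ preserves these data.
\end{proof}

The \emph{$A$-cell} of $P$ is the set of tuples $P'$ with $L'_l\in L_l\Sym(A)$ for all $l\in[m]$. The $A$-cells partition $\Omega$. The sets $A_j$ and the action of $\Lambda_i^A$ are constant on each cell. Moreover, the cell of $P$ is the Cartesian product
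\begin{equation}\label{eq:cell}
P_1\Sym(A_1)\times\cdots\times P_m\Sym(A_m),
\end{equation}
because both descriptions say that the chains outside $A$ are unchanged.

Let $Q_j^A$ be the average of $T_j^\sigma$ over $\sigma\in\Sym(A)$. On each cell, it averages over the $j$-th factor of \eqref{eq:cell}. Therefore $Q_1^A,\dots,Q_m^A$ are commuting projectors. They also commute with $\Lambda_i^A$ and with
\[
\Pi_{w,A}=\sum_{\sigma\in\Sym(A)}\Pi_{w\sigma},
\]
which is multiplication by the indicator of a union of $A$-cells.

\section{Majority operators with small query error}\label{sec:majority}

We want a unitary that carries $\Omega_w$ to $\Omega_{\id}$ and nearly commutes with $O$ on the adversary's states. For a transposition $\tau$, the operators $T_1^\tau,\dots,T_m^\tau$ commute and have eigenvalues $\pm1$. We treat these eigenvalues as votes.

\begin{definition}
The \emph{majority operator} of a transposition $\tau$ is
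\[
J^\tau=\sign(T_1^\tau+\cdots+T_m^\tau).
\]
The \emph{tie projector} $B_i^\tau$ projects onto the kernel of $\sum_{j\ne i}T_j^\tau$. For an involution $h$ we put $J^h=\prod_{\tau\in h}J^\tau$, and for a triple $\bh=(h_1,h_2,h_3)$ of involutions we put
\[
V_\bh=J^{h_3}J^{h_2}J^{h_1}.
\]
\end{definition}

Since $m$ is odd, $J^\tau$ is a self-adjoint unitary. The factors of $J^h$ commute by Fact~\ref{fa:commute}(a). Majority is an odd function on $\{\pm1\}^m$, so $J^\tau$ is a linear combination of products of an odd number of the $T_j^\tau$. Likewise, $B_i^\tau$ is a combination of products of an even number. Fact~\ref{fa:commute}(d) now gives
\begin{equation}\label{eq:fibers}
J^\tau\Pi_w=\Pi_{w\tau}J^\tau,\qquad
B_i^\tau\Pi_w=\Pi_wB_i^\tau,\qquad
V_\bh\Pi_w=\Pi_{wh_1h_2h_3}V_\bh .
\end{equation}

\begin{example}
For two rounds, $J^\tau=\frac12(T_1^\tau+T_2^\tau+T_3^\tau-T_1^\tau T_2^\tau T_3^\tau)$. On the subspace where the second and third votes agree, it equals $T_2^\tau$, which leaves $P_1$ unchanged. Where the first and third agree, it equals $T_1^\tau$, which leaves $P_2$ unchanged. In this way one operator can avoid whichever oracle is being queried.
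\end{example}

The \emph{cone} of a transposition $\tau\in h_l$ is obtained by starting from $A=\tau$ and replacing $A$ with $A\cup h_p(A)$ for $p=l-1,\dots,1$, in this order. A cone has between $2$ and $8$ elements. Let $\cC(\bh)$ be the multiset of the cones of all transpositions of $h_1,h_2,h_3$. Our first theorem bounds the error of one query by differences taken inside cones.

\begin{theorem}\label{th:local}
For every key $k$, permutation $w$, triple of involutions $\bh$, and function $f:\Omega\to\cH$,
\[
\bigl\|[O,V_\bh]\Pi_wf\bigr\|^2\le12\cdot7^s\sum_{A\in\cC(\bh)}\sum_{(i,S)}
\E_P\Bigl[\one\{W\in w\Sym(A)\}\sum_{x\in A_i}\sum_{a,a'\in A_S}e^f_{i,S}(P,x,a,a')\Bigr].
\]
\end{theorem}

Our second theorem shows that the error is small on average over the keys. Let $\cW$ be the set of permutations of $X$ with at most $\kappa$ cycles.

\begin{theorem}\label{th:average}
For each $w\in\cW$ there is a distribution $\mu_w$ on triples of involutions with $wh_1h_2h_3=\id$ such that, for every $q$-query adversary and every $0\le\ell<q$,
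\[
\Delta_\ell:=\E_k\sum_{w\in\cW}\E_{\bh\sim\mu_w}\bigl\|[O,V_\bh]\Pi_w\psi_\ell\bigr\|^2
\le n^{14}\left(\frac{Cnq}{N}\right)^{s}.
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:proofs}.

\subsection{Preliminary results}

We first show that a query notices a majority operator only through ties.

\begin{lemma}\label{le:tie}
For every involution $h$ and every $f$,
\[
\|[O,J^h]f\|^2\le4\sum_{i\in[m]}\sum_{\tau\in h}\|\Lambda_i^\tau B_i^\tau f\|^2 .
\]
\end{lemma}
\begin{proof}
Let $F$ be the set of fixed points of $h$. The projectors $\Lambda_i^F$ and $\Lambda_i^\tau$, for $i\in[m]$ and $\tau\in h$, are mutually orthogonal and sum to $I$. They commute with $O$ and, by Fact~\ref{fa:commute}(b), with $T_j^{\tau'}$ for all $j$ and all $\tau'\in h$. We may therefore treat their ranges separately.

By Fact~\ref{fa:commute}(c), the commutator vanishes on the range of $\Lambda_i^F$. By the same fact, on the range of $\Lambda_i^\tau$ the operator $O$ commutes with $J^{\tau'}$ for every other $\tau'\in h$, and with $T_j^\tau$ for $j\ne i$. A sum of $2s$ votes is even, so with $\sign(0)=0$ we have
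\[
J^\tau=T_i^\tau B_i^\tau+\sign\Bigl(\sum_{j\ne i}T_j^\tau\Bigr).
\]
It follows that
\[
\|[O,J^h]\Lambda_i^\tau f\|=\|[O,T_i^\tau]B_i^\tau\Lambda_i^\tau f\|\le2\|\Lambda_i^\tau B_i^\tau f\|.\qedhere
\]
\end{proof}

Next we choose the distributions $\mu_w$. Almost every permutation belongs to $\cW$.

\begin{fact}\label{fa:cycles}
A uniform permutation of $X$ lies outside $\cW$ with probability at most $N^{-6m}$.
\end{fact}
\begin{proof}
The number $\xi$ of its cycles is distributed as a sum of independent Bernoulli variables with means $1,1/2,\dots,1/N$. Hence $\E\,2^\xi=N+1$, and $\Pr[\xi>\kappa]\le(N+1)N^{-7m}\le N^{-6m}$.
\end{proof}

For $A\subseteq X$, put $d(w,A)=|w(A)\setminus A|$. A permutation $w$ with few cycles has roughly $N^{d}$ small sets with $d(w,A)=d$, while a triple has $O(N)$ cones. The next lemma says that the cones can be spread almost evenly over these sets.

\begin{lemma}\label{le:factor}
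For each $w\in\cW$ there is a distribution $\mu_w$ on triples of involutions with $wh_1h_2h_3=\id$ such that every set $A$ has expected multiplicity at most $C\kappa^4N^{1-d(w,A)}$ in $\cC(\bh)$.
\end{lemma}
\begin{proof}
Fix a longest cycle of $w$. Its length is at least $N/\kappa\ge2\kappa$. Fix a set $G$ containing one point from each of the other cycles. Choose distinct points $z_u$, for $u\in G$, uniformly from the longest cycle, and let $h_1=\prod_{u\in G}(u\,z_u)$.

Each of these transpositions merges two cycles, so $\bar w=wh_1$ is an $N$-cycle. Write $X=\{c_j:j\in\mathbb Z_N\}$ with $\bar w(c_j)=c_{j+1}$. Choose $\alpha\in\mathbb Z_N$ uniformly and set
\[
h_2(c_j)=c_{\alpha-j},\qquad h_3(c_j)=c_{\alpha+1-j}.
\]
Then $h_3h_2=\bar w$, and so $wh_1h_2h_3=\id$.

Fix $A$ with $2\le|A|\le8$. Put $d=d(w,A)$ and $g=|A\cap G|$; neither is random. Each involution has at most four transpositions inside $A$, so the multiplicity of $A$ is at most $12$. It remains to bound the probability that $A$ is a cone.

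If $A$ is a transposition of $h_1$, then $d\le2$. This event has probability at most $\kappa/N$, and hence at most $\kappa N^{1-d}$.

Suppose that $A$ is the cone of a transposition of $h_2$ or $h_3$. Then $A=A'\cup h_1(A')$, where $A'$ has one of the forms
\[
\{c_j,c_{\alpha-j}\}\qquad\text{or}\qquad\{c_{j-1},c_j,c_{\alpha-j},c_{\alpha+1-j}\}.
\]
In both cases $d(\bar w,A')\le2$. The set $A$ is invariant under $h_1$, so it contains exactly $g$ of the pairs $\{u,z_u\}$. Thus $g\le4$ and $|A\setminus A'|\le g$. Also $w(A)=\bar w(A)$, and adding one point to a set raises $d(\bar w,\cdot)$ by at most one. Hence $d\le g+2$.

For this event to occur, the $g$ points $z_u$ with $u\in A\cap G$ must lie in $A$, which has probability at most $(16\kappa/N)^g$. Given all the $z_u$, the reflection $h_2$ must map a point of $A$ into $A$, which has probability at most $64/N$. So the probability of the event is either zero or at most
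\[
64(16\kappa)^gN^{-g-1}\le64(16\kappa)^4N^{1-d}.\qedhere
\]
\end{proof}

The bound on the number of queries enters through the following estimate for differences at uniformly random locations. Its proof is in the appendix.

\begin{lemma}\label{le:influence}
For $0\le\ell<q$, $f=\psi_\ell$ and every pair $(i,S)$,
\[
N^{-2s}\sum_{x\in X}\sum_{a,b\in X^S}\E_P\,e^f_{i,S}(P,x,a,b)\le(8q/N)^s .
\]
\end{lemma}

The locations in Theorem~\ref{th:local} are not uniform, since they lie on related chains. We use small graphs to describe how they are related.

\begin{definition}
A \emph{pattern} $\Gamma$ is a directed graph whose vertices are divided into layers $1,\dots,m$, each of size at most $9$. Every edge goes from a layer $j$ to layer $j+1$, taken cyclically, and all in-degrees and out-degrees are at most one. A \emph{copy} of $\Gamma$ in $(P,k)$ is a labeling $\phi$ of the vertices by elements of $X$ that is injective on each layer and satisfies
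\[
\phi(z')=P_j(\phi(z))\oplus k_j\qquad\text{for every edge $z\to z'$ leaving layer $j$.}
\]
\end{definition}

The components of a pattern are directed paths, possibly with a single vertex, and at most nine directed cycles. We write $d(\Gamma)$ for the number of paths. It equals the number of vertices minus the number of edges.

The last lemma shows that, for almost every $P$, the keys alone spread out the labels of suitable vertices. This is where we use the independence of the round keys.

\begin{lemma}\label{le:count}
Let $\Gamma$ be a pattern with a set $M$ of $2s+1$ marked vertices. Suppose that at most $s+1$ marked vertices have an incoming edge, and that those lie in distinct layers. For $y:M\to X$ let
\[
F_y(P)=N^{|M|-d(\Gamma)}\,\E_k\,\#\{\text{copies $\phi$ of $\Gamma$ in $(P,k)$ with $\phi|_M=y$}\}.
\]
Then $F_y(P)\le N^{m+9}$ for all $P$, and
\[
\Pr_P[F_y(P)>K]\le2N^{-5m},\qquad\text{where }K=(9\kappa)^9\,2^m(45n)^{s+1}.
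\]
\end{lemma}
\begin{proof}
Given $(P,k)$, the labels on a component are determined by any one of them. There are at most $d(\Gamma)+9$ components and $|M|=m$, which gives the first claim.

Call a directed walk of positive length a \emph{segment} if it starts and ends at marked vertices and has no marked vertex in between. Let $\nu$ be the number of segments, and let $d_1$ be the number of path components that contain a mark. Then $\nu=|M|-d_1$. Distinct segments are edge-disjoint and end at distinct marks. So $\nu\le s+1$, and the last edges of the segments leave distinct layers.

Let $\Gamma_0$ consist of the marks and the segments. Let $Z(P)$ count the pairs $(k,\phi)$ in which $\phi$ is a copy of $\Gamma_0$ in $(P,k)$ that extends $y$.

\emph{Reduction to $Z$.} By Fact~\ref{fa:cycles} and a union bound over the $N^m$ keys, with probability at least $1-N^{-5m}$ we have $W\in\cW$ for every key. Consider such a $P$. Each of the $d(\Gamma)-d_1$ unmarked paths has at most $N$ labelings. On an unmarked cycle, a label in layer~$1$ must lie on a cycle of $W$ of length at most $9$, so there are at most $9\kappa$ labelings. The labels on the other components are determined by $y$. Therefore
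\begin{equation}\label{eq:FZ}
F_y(P)\le(9\kappa)^9N^{\nu-m}Z(P).
\end{equation}

\emph{A conditional expectation.} Put $r=5n$ and $p=9(r-1)$. Let $\cE$ be any event of positive probability that is defined by prescribing at most $p$ values of each $P_j$. We claim that
\begin{equation}\label{eq:conditional}
\E[Z\mid\cE]\le(9r)^\nu N^{m-\nu}.
\end{equation}
Classify the pairs $(k,\phi)$ counted by $Z$ according to the set $H$ of segments whose last edge uses a value prescribed by $\cE$. If $z\to z'$ is such an edge and it leaves layer $j$, then $k_j=P_j(\phi(z))\oplus y(z')$ has at most $p$ possible values. These layers $j$ are distinct, so at most $p^{|H|}N^{m-|H|}$ keys can occur in the class $H$.

Fix $H$ and one of these keys. There is at most one corresponding $\phi$. Search for it by following the segments one at a time, sampling values of $P$ as they are needed. Stop if two vertices of a layer receive the same label, or if the labeling falls outside the class $H$. At the last edge $z\to z'$ of a segment outside $H$, the requested value is not prescribed by $\cE$. It has not been sampled before, because labels within a layer are distinct. It is thus uniform on at least $N-9r\ge N/2$ values, and it must equal $y(z')\oplus k_j$. The search therefore succeeds with probability at most $(2/N)^{\nu-|H|}$. Summing over $H$ gives
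\[
\E[Z\mid\cE]\le\sum_Hp^{|H|}N^{m-|H|}(2/N)^{\nu-|H|}=(p+2)^\nu N^{m-\nu},
\]
which proves \eqref{eq:conditional}.

\emph{Moments.} The variable $Z$ is a sum of indicators of events, each of which prescribes at most nine values of each $P_j$. For $1\le l\le r$, expand $Z^{l-1}$ in these indicators and apply \eqref{eq:conditional} to each nonzero product. This gives $\E Z^l\le(9r)^\nu N^{m-\nu}\,\E Z^{l-1}$. By Markov's inequality for $Z^r$,
\[
\Pr\bigl[Z>2^m(9r)^\nu N^{m-\nu}\bigr]\le2^{-mr}=N^{-5m}.
\]
Together with \eqref{eq:FZ}, this proves the lemma.
\end{proof}

\subsection{Proofs of the two theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Put $V_1=I$, $V_2=J^{h_1}$ and $V_3=J^{h_2}J^{h_1}$. Expanding the commutator of a product and applying Lemma~\ref{le:tie}, we get
\begin{equation}\label{eq:three}
\|[O,V_\bh]\Pi_wf\|^2
\le3\sum_{l=1}^3\|[O,J^{h_l}]V_l\Pi_wf\|^2
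\le12\sum_{l=1}^3\sum_{\tau\in h_l}\sum_{i\in[m]}\|\Lambda_i^\tau B_i^\tau V_l\Pi_wf\|^2 .
\end{equation}
Fix $l,\tau,i$, and let $A$ be the cone of $\tau$. The operator $Y=V_l^*\Lambda_i^\tau B_i^\tau V_l$ is a projector. By \eqref{eq:fibers}, it commutes with the projector onto each fiber. The corresponding term of \eqref{eq:three} is therefore
\begin{equation}\label{eq:enlarge}
\|Y\Pi_wf\|^2\le\|Y\Pi_{w,A}f\|^2 .
\end{equation}

Most factors of $V_l$ cancel in $Y$. By Fact~\ref{fa:commute}(a,b), the factors of $J^{h_{l-1}}$ whose transpositions are disjoint from $\tau$ commute with $\Lambda_i^\tau B_i^\tau$. If $l=3$, the factors of $J^{h_1}$ whose transpositions are disjoint from $\tau\cup h_2(\tau)$ then cancel in the same way. Hence
\[
Y=\widetilde V^*\Lambda_i^\tau B_i^\tau\widetilde V,
\]
where $\widetilde V$ is a product of operators $J^{\tau'}$ with $\tau'\subseteq A$. Since $\widetilde V$ commutes with $\Lambda_i^A$, we have $Y\preceq\Lambda_i^A$.

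Now suppose that $Q_j^Af'=f'$ for at least $s+1$ indices $j\ne i$. For these indices, $T_j^{\tau'}f'=f'$ for every transposition $\tau'\subseteq A$. These $s+1$ votes decide the majority and exclude a tie. Thus $\widetilde Vf'=f'$ and $B_i^\tau f'=0$, so $Yf'=0$.

The range of $Y$ consequently lies in the sum of those joint eigenspaces on which at least $s$ of the $2s$ projectors $Q_j^A$, $j\ne i$, vanish. These projectors commute with $\Lambda_i^A$, and we conclude that
\begin{equation}\label{eq:Ybound}
Y\preceq\Lambda_i^A\sum_{\substack{S\subseteq[m]\setminus\{i\}\\|S|=s}}\ \prod_{j\in S}(I-Q_j^A).
\end{equation}

Finally, restrict attention to one $A$-cell. Every $\rho\in\Sym(A_j)$ is a product of at most seven distinct transpositions. Telescoping $I-R_j^\rho$ along this product, applying Cauchy--Schwarz, and averaging over $\rho$ gives
\[
I-Q_j^A\preceq7\sum_{a_j,a_j'\in A_j}\bigl(I-R_j^{(a_j\,a_j')}\bigr)^2 .
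\]
Both sides are positive semidefinite and act only on the $j$-th factor of \eqref{eq:cell}. We may therefore take the tensor product over $j\in S$, which yields
\[
\prod_{j\in S}(I-Q_j^A)\preceq7^s\sum_{a,a'\in A_S}D_{a,a'}^*D_{a,a'}
\]
on the cell. There $\Lambda_i^A$ acts as a fixed projector on $\cH$. Summing over the cells selected by $\Pi_{w,A}$, and substituting into \eqref{eq:Ybound}, \eqref{eq:enlarge} and \eqref{eq:three}, proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:average}]
Take $\mu_w$ from Lemma~\ref{le:factor}, and apply Theorem~\ref{th:local} with $f=\psi_\ell$. Given $W$ and a set $A$ of size at most $8$, at most $8!$ permutations $w$ satisfy $W\in w\Sym(A)$. Each of them has $d(w,A)=d(W,A)$. Hence
\begin{equation}\label{eq:sumA}
\Delta_\ell\le C^s\kappa^4\sum_{(i,S)}\E_{k,P}\sum_{2\le|A|\le8}N^{1-d(W,A)}
\sum_{x\in A_i}\sum_{a,a'\in A_S}e^f_{i,S}(P,x,a,a'),
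\end{equation}
where $k$ and $P$ are independent and uniform. There are at most $m4^s$ pairs $(i,S)$. Fix one, and write $e=e^f_{i,S}$.

\emph{From sets to patterns.} Given $(P,k,A)$, form the pattern on the vertex set $[m]\times A$ with the edges $(j,c)\to(j+1,c)$ for $j<m$, and the edges $(m,c)\to(1,W(c))$ for those $c$ with $W(c)\in A$. It has $d(W,A)$ paths. The labeling $\phi(j,c)=L_{j-1}(c)$ is a copy of it, and $A$ can be recovered from this copy.

After the elements of $A$ are numbered, the pattern is specified by a partial injection on at most eight points. So there are at most $C$ possible patterns. Choosing $x,a,a'$ amounts to choosing a vertex $v$ in layer $i$ and vertices $u_j,u_j'$ in each layer $j\in S$. There are at most $8^{2s+1}$ such choices, and the term vanishes unless $u_j\ne u'_j$ for all $j$. The expectation in \eqref{eq:sumA} is thus at most a sum of $C^s$ quantities of the form
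\[
\Phi=N^{1-d(\Gamma)}\,\E_{k,P}\sum_{\phi\text{ copy of }\Gamma}e\bigl(P,\phi(v),\phi(u),\phi(u')\bigr),
\]
where $\Gamma$ has at most eight vertices in each layer.

\emph{Routing through a new vertex.} Lemma~\ref{le:count} does not yet apply, because $u_j$ and $u_j'$ may both have incoming edges. Add an isolated vertex $\beta_j$ to each layer $j\in S$, and call the result $\Gamma^+$. Every copy of $\Gamma$ extends to at least $(N/2)^s$ copies of $\Gamma^+$. Given such a copy, let $a_j,a_j',b_j$ be the labels of $u_j,u_j',\beta_j$. With $\sigma=(a_j\,b_j)$ and $\sigma'=(a_j'\,b_j)$ we have $(a_j\,a_j')=\sigma\sigma'\sigma$, and so
\[
I-R_j^{(a_j\,a_j')}=(I-R_j^\sigma)+R_j^\sigma(I-R_j^{\sigma'})+R_j^{\sigma\sigma'}(I-R_j^\sigma).
\]
Let $\gamma\in\{1,2,3\}^S$ select one of these three terms for each $j$. According to $\gamma_j$, let $(\rho_j^\gamma,u_j^\gamma)$ be $(\id,u_j)$, $(\sigma,u_j')$ or $(\sigma\sigma',u_j)$. Let $P^\gamma$ be obtained from $P$ by replacing $P_j$ with $P_j\rho_j^\gamma$ for all $j\in S$. Since $i\notin S$, the projector $\Lambda_{i,x}$ acts identically at $P$ and at $P^\gamma$. By Cauchy--Schwarz,
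\[
e\bigl(P,\phi(v),\phi(u),\phi(u')\bigr)\le3^s\sum_\gamma e\bigl(P^\gamma,\phi(v),\phi(u^\gamma),\phi(\beta)\bigr).
\]

The permutation $\rho_j^\gamma$ of the three labels corresponds to a permutation $\hat\rho_j$ of the vertices $u_j,u_j',\beta_j$ that depends only on $\gamma_j$. Form $\Gamma^\gamma$ from $\Gamma^+$ by replacing every edge $z\to z'$ that leaves one of these vertices with the edge $\hat\rho_j^{-1}(z)\to z'$. This is a pattern with $d(\Gamma^\gamma)=d(\Gamma)+s$, and no $\beta_j$ has an incoming edge in it.

A labeling $\phi$ that is injective on layers is a copy of $\Gamma^+$ in $(P,k)$ if and only if it is a copy of $\Gamma^\gamma$ in $(P^\gamma,k)$. For fixed $\phi$, the map $P\mapsto P^\gamma$ is a bijection of $\Omega$. Changing variables separately for each $\phi$ gives
\begin{equation}\label{eq:rerouted}
\Phi\le6^s\sum_\gamma N^{1-d(\Gamma^\gamma)}\,\E_{k,P}\sum_{\phi\text{ copy of }\Gamma^\gamma}
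e\bigl(P,\phi(v),\phi(u^\gamma),\phi(\beta)\bigr).
\end{equation}

\emph{Averaging over the keys.} In $\Gamma^\gamma$, mark $v$ and all the vertices $u_j^\gamma$ and $\beta_j$. These $2s+1$ marks satisfy the hypothesis of Lemma~\ref{le:count}. Since $e$ does not depend on $k$, the summand for $\gamma$ in \eqref{eq:rerouted} equals
\[
N^{-2s}\sum_{x\in X}\sum_{a,b\in X^S}\E_P\bigl[F_{(x,a,b)}(P)\,e(P,x,a,b)\bigr].
\]
By Lemma~\ref{le:influence}, the part where $F_{(x,a,b)}(P)\le K$ contributes at most $K(8q/N)^s$. By Lemma~\ref{le:count} and the bound $e\le4^s$, the remaining part contributes at most
\[
N\cdot2N^{-5m}\cdot N^{m+9}\cdot4^s=2\cdot4^sN^{6-8s}\le2(4/N)^s .
\]
Collecting the factors gives $\Delta_\ell\le C^s\kappa^{13}n^{s+1}(q/N)^s$. Since $\kappa^{13}=(7m)^{13}n^{13}\le C^sn^{13}$, the theorem follows.
\end{proof}

\section{Quantum security of key-alternating ciphers}\label{sec:security}

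We now add up the errors of the individual queries.

\begin{theorem}\label{th:main}
There is an absolute constant $C$ such that, for all $2\le t\le N^{1/3}$ and $q\ge1$,
\[
\Adv_t(q)\le n^7\,q\left(\frac{Cnq}{N}\right)^{s/2},\qquad\text{where }s=\lfloor t/2\rfloor .
\]
\end{theorem}
\begin{proof}
By Fact~\ref{fa:rounds} we may assume $t=2s$, at the cost of increasing $C$. Since $t\le N^{1/3}$, condition \eqref{eq:parameters} holds once $n$ exceeds an absolute constant. For smaller $n$, the claimed bound is at least one if $C$ is large enough.

Fix an adversary, and let $p(k,w)$ be its acceptance probability when $P$ is uniform on the fiber $\Omega_w$ of the key $k$. This is the probability that the final measurement accepts the unit vector $\sqrt{N!}\,\Pi_w\psi_q$. By Section~\ref{sec:chains}, the advantage is at most $\E_{k,w}|p(k,\id)-p(k,w)|$.

Fix $k$, $w\in\cW$ and a triple $\bh$ in the support of $\mu_w$, and write $V=V_\bh$. The function $\psi_0$ is constant, so every switching operator fixes it, and $V\psi_0=\psi_0$. The unitary $V$ acts only on the argument $P$. It therefore commutes with each $U_\ell$ and with the final measurement. In particular,
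\[
\psi_{\ell+1}-V\psi_{\ell+1}=U_{\ell+1}\bigl(O(\psi_\ell-V\psi_\ell)+[O,V]\psi_\ell\bigr).
\]
Apply $\Pi_{\id}$ to both sides. It commutes with $O$ and $U_{\ell+1}$, and $\Pi_{\id}V=V\Pi_w$ by \eqref{eq:fibers}. By induction,
\[
\|\Pi_{\id}\psi_q-V\Pi_w\psi_q\|\le\sum_{\ell=0}^{q-1}\|[O,V]\Pi_w\psi_\ell\|.
\]
The acceptance probabilities of two unit vectors differ by at most their distance, and $V$ does not change acceptance probabilities. Thus
\[
|p(k,\id)-p(k,w)|\le\sqrt{N!}\sum_{\ell=0}^{q-1}\|[O,V]\Pi_w\psi_\ell\|.
\]
Average this over $k$, $w$ and $\bh\sim\mu_w$, using the trivial bound for $w\notin\cW$. Each $w$ has probability $1/N!$. By Fact~\ref{fa:cycles} and Cauchy--Schwarz, the advantage is at most
\[
N^{-6m}+\sum_{\ell=0}^{q-1}\sqrt{\Delta_\ell}.
\]
Theorem~\ref{th:average} bounds the sum, and the first term is absorbed by increasing $C$.
\end{proof}

\begin{corollary}\label{co:queries}
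For $2\le t\le N^{1/3}$ and $s=\lfloor t/2\rfloor$, an adaptive Q2 adversary with constant advantage against the $t$-round KAC makes
\[
\Omega\bigl(N^{s/(s+2)}/n^5\bigr)
\]
queries. Moreover, for large $n$ and $t=8n$, an adversary making at most $N/(2Cn)$ queries has advantage at most $n^7/N$, where $C$ is the constant of Theorem~\ref{th:main}.
\end{corollary}
\begin{proof}
Constant advantage requires $q^{s+2}=\Omega(C^{-s}N^s/n^{s+14})$, and $(s+14)/(s+2)\le5$. For the second claim, Theorem~\ref{th:main} gives the bound $n^7N2^{-2n}$.
\end{proof}

\subsection{Improvements over earlier security bounds}

A Q1 adversary is a special case of a Q2 adversary, so Corollary~\ref{co:queries} holds in both models. Table~\ref{ta:compare} compares the exponents. For every $t\ge4$, ours exceeds the earlier adaptive exponent $1/3$. It also exceeds the exponents previously proved against non-adaptive adversaries in either model. For $t\in\{2,3\}$ we recover the exponent of \citet{Alagic26}, whose bound is better by a factor polynomial in $n$.

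\begin{table}[ht]
\centering
\begin{tabular}{l|cccc|c}
Number of rounds $t$ & $2$ & $4$ & $6$ & $10$ & $t\to\infty$\\\hline
Adaptive Q2 \citep{Alagic26} & $1/3$ & $1/3$ & $1/3$ & $1/3$ & $1/3$\\
Non-adaptive Q2 \citep{Bai25} & $1/4$ & $3/8$ & $5/12$ & $9/20$ & $1/2$\\
Non-adaptive Q1 \citep{Bai25} & $2/5$ & $4/9$ & $6/13$ & $10/21$ & $1/2$\\
Adaptive Q2 (Corollary~\ref{co:queries}) & $1/3$ & $1/2$ & $3/5$ & $5/7$ & $1$\\\hline
Classical attack \citep{Bogdanov12} & $2/3$ & $4/5$ & $6/7$ & $10/11$ & $1$
\end{tabular}
\caption{Exponents of $N$ in query bounds, ignoring factors polynomial in $n$. The first row is the two-round bound, which carries over to more rounds as in Fact~\ref{fa:rounds}.}
\label{ta:compare}
\end{table}

For fixed $t\ge2$ and $n\to\infty$, Corollary~\ref{co:queries} and the classical attack place the quantum query complexity between
\[
N^{1-\frac{4}{t+3}-o(1)}\qquad\text{and}\qquad O\bigl(N^{1-\frac1{t+1}}\bigr).
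\]
The number of rounds needed to resist $N^{1-\epsilon}$ queries is therefore $\Theta(1/\epsilon)$ in the classical, Q1 and Q2 models alike.

\section{Conclusions}\label{sec:conclusions}

We have shown that key-alternating ciphers with independent round keys have security $N^{1-\Theta(1/t)}$ against adaptive quantum adversaries with two-sided superposition access to every oracle. The proof moves between the ideal and real experiments with majority operators. It needs no database of queries, and so it continues to work beyond $N^{1/2}$ queries.

The exact exponent remains open for every $t\ge2$. For even $t$, our bound $t/(t+4)$ is weaker than the classical $t/(t+1)$ for two reasons: a tie involves only half of the other oracles, and we add the errors of successive queries in norm. Our constants and powers of $n$ are also too large to give useful guarantees at block lengths such as $n=128$.

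Finally, Theorem~\ref{th:local} holds for each key separately, and the distribution of the keys enters only through Lemma~\ref{le:count}. A suitable version of that lemma for correlated keys would extend the result to nontrivial key schedules.

\appendix

\section{Omitted proofs}

\subsection{Proof of Lemma~\ref{le:influence}}

\begin{proof}
For $\mathbf x,\mathbf y\in X^q$, let $\chi_{\mathbf x,\mathbf y}$ be the function on $\Sym(X)$ that indicates whether $\pi(x_l)=y_l$ for all $l\in[q]$. Let $\cV$ be the span of these functions. Summing over some of the $y_l$ shows that $\cV$ also contains the indicators of fewer than $q$ such conditions.

Every entry of $O_P$, for forward and inverse queries alike, is a linear combination of indicators $\one\{P_j(x)=y\}$. Each coordinate of $\psi_\ell$ is therefore a polynomial of degree at most $q$ in these indicators, and so it lies in $\cV^{\otimes m}$.

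Let $\bar R=\E_{a,b\in X}R^{(a\,b)}$, acting on functions of a single permutation. Each $R^{(a\,b)}$ is a self-adjoint involution, so $\bar R$ is self-adjoint and
\[
\E_{a,b\in X}\bigl(I-R^{(a\,b)}\bigr)^*\bigl(I-R^{(a\,b)}\bigr)=2(I-\bar R).
\]
We have $R^{(a\,b)}\chi_{\mathbf x,\mathbf y}=\chi_{(a\,b)\mathbf x,\mathbf y}$. For fixed $\mathbf y$, consider the linear map from $\mathbb C^{X^q}$ to $\cV$ that sends the basis vector $\mathbf x$ to $\chi_{\mathbf x,\mathbf y}$. It intertwines $\bar R$ with the transition matrix of the chain $\mathbf x\mapsto(a\,b)\mathbf x$.

This matrix is symmetric and stochastic. Its diagonal entries are at least $1-2q/N$, because $\mathbf x$ moves only if it contains $a$ or $b$. By Gershgorin's theorem, its eigenvalues lie in $[1-4q/N,1]$. Hence $\cV$ is spanned by eigenvectors of $\bar R$ with eigenvalues in this interval, and $0\preceq2(I-\bar R)\preceq(8q/N)I$ on $\cV$.

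Write $\bar R_j$ for $\bar R$ acting on $P_j$. The projectors $\Lambda_{i,x}$ are mutually orthogonal, so the left-hand side of the lemma is at most
\[
\E_{a,b\in X^S}\|D_{a,b}\psi_\ell\|^2
=\Bigl\langle\psi_\ell,\ \prod_{j\in S}2(I-\bar R_j)\,\psi_\ell\Bigr\rangle
\le(8q/N)^s.\qedhere
\]
\end{proof}

\end{document}
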